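\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sfp}{\mathsf{p}}
\newcommand{\sfg}{\mathsf{g}}
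\newcommand{\sfm}{\mathsf{m}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\step}[1]{\smallskip\emph{#1}}

\begin{document}

\title[Counterexamples of every finite smoothness]{Prime orbit theorems and mixing rates for Anosov flows: Counterexamples of every finite smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bowen--Ruelle conjecture predicts that every topologically mixing Anosov flow mixes exponentially fast. We show that it is false in class $C^r$ for every finite $r$. More precisely, we construct a topologically mixing $C^r$ Anosov flow that is exponentially mixing neither for its SRB measure nor for its measure of maximal entropy, and whose prime orbit theorem admits no exponential error bound. Its strong stable and unstable foliations are not jointly integrable. Such flows are generic in the $C^r$ closure of a family of $C^\infty$ suspension flows.
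\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Anosov flows, whose first examples were the geodesic flows of negatively curved manifolds, are the basic models of chaotic dynamics in continuous time. Their qualitative statistical theory is classical. A topologically mixing Anosov flow $\varphi_t$ is mixing for the equilibrium state of every H\"older potential \cite{BR75}. This includes the SRB measure, which describes the orbit of Lebesgue almost every point, and the measure of maximal entropy. Moreover, the number $\pi(t)$ of primitive closed orbits of length at most $t$ obeys the prime orbit theorem $\pi(t)\sim\Li(e^{ht})$ \cite{Ma69,PP83}. Here $h$ is the topological entropy and $\Li(y)\coloneqq\int_2^y\frac{du}{\log u}$.

The quantitative theory asks for exponential rates in both statements. The flow is \emph{exponentially mixing} for an invariant probability measure $\fm$ if there are $C,c>0$ such that
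\begin{equation}\label{eqMixing}
\Bigl|\int\Phi\cdot(\Psi\circ\varphi_t)\,d\fm-\int\Phi\,d\fm\int\Psi\,d\fm\Bigr|\leq Ce^{-ct}\norm{\Phi}_{\Lip}\norm{\Psi}_{\Lip}
\end{equation}
for all $t\geq0$ and all Lipschitz functions $\Phi,\Psi$. By mollification, H\"older or smoother observables give the same notion. The prime orbit theorem has an \emph{exponential error bound} if, for some $c>0$,
\begin{equation}\label{eqPOT}
\pi(t)=\Li(e^{ht})+O\bigl(e^{(h-c)t}\bigr).
\end{equation}

R.~Bowen and D.~Ruelle \cite{BR75} asked whether mixing Axiom~A flows mix exponentially. D.~Ruelle \cite{Ru83} and M.~Pollicott \cite{Po85} found counterexamples with totally disconnected cross-sections and locally constant return times. These are not Anosov flows, and the assertion that every mixing Anosov flow mixes exponentially became known as the \emph{Bowen--Ruelle conjecture}. It is stated for the SRB measure in \cite{BW20}, and for $C^r$ flows and all H\"older equilibrium states in \cite{TZ23}.

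Much evidence supports it. Following N.~Chernov \cite{Ch98}, D.~Dolgopyat \cite{Do98} proved exponential mixing for the SRB measure when the strong foliations are $C^1$ and not jointly integrable. M.~Pollicott and R.~Sharp \cite{PS98} deduced \eqref{eqPOT} for negatively curved surfaces from his estimates. C.~Liverani \cite{Li04} treated contact flows, and O.~Butterley and K.~War \cite{BW20} treated non-integrable flows with a $C^{1+}$ stable bundle. In dimension three, M.~Tsujii and Z.~Zhang proved the following \cite[Theorems~1.1 and~1.2]{TZ23}.

\begin{theorem*}[M.~Tsujii \& Z.~Zhang]
A topologically mixing $C^\infty$ Anosov flow on a closed $3$-manifold is exponentially mixing for every H\"older equilibrium state and satisfies \eqref{eqPOT}.
\end{theorem*}

They note that class $C^r$ suffices for some $r$ depending on the ratios of the hyperbolicity rates.

Each of these results rests on a quantitative form of non-integrability. For H\"older roof functions such a condition has to be imposed. D.~Dolgopyat \cite{Do00} showed that it is generic over subshifts of finite type. Z.~Li and T.~Zheng \cite{LZ23} showed that their strong non-integrability condition, which gives \eqref{eqPOT} for iterates of expanding Thurston maps, is generic among H\"older potentials. They point out that this approach does not reach smooth systems, for which M.~Field, I.~Melbourne, and A.~T\"or\"ok \cite{FMT07} proved that superpolynomial mixing is generic. For Anosov flows, the Bowen--Ruelle conjecture says in effect that smoothness makes the quantitative condition automatic. We prove that no finite amount of smoothness does.

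\begin{thmx}[Counterexamples]\label{thmMain}
For each integer $r\geq2$ there is a $C^r$ Anosov flow on a closed manifold of dimension $8000r+3$ with the following properties:
\begin{enumerate}
\item[(i)] It is topologically mixing, and its strong stable and strong unstable foliations are not jointly integrable.
\item[(ii)] It is not exponentially mixing for its SRB measure.
\item[(iii)] It is not exponentially mixing for its measure of maximal entropy.
\item[(iv)] The estimate \eqref{eqPOT} fails for every $c>0$.
\end{enumerate}
\end{thmx}

Replacing $r$ by $r+1$ gives flows generated by $C^r$ vector fields. The examples are suspensions of Anosov diffeomorphisms $f$ of a torus under roof functions $\tau$. The pairs $(f,\tau)$ that we use form an open subset $\cX^r$ of an affine Banach space; see Definition~\ref{defSystem}. Theorem~\ref{thmMain} follows from the next statement.

\begin{thmx}[Genericity]\label{thmGeneric}
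There is a nonempty set $\cG\subseteq\cX^r$ of $C^\infty$ pairs such that, for each $(f,\tau)$ in a residual subset of the closure of $\cG$ in $\cX^r$, the suspension flow has Properties~\textup{(i)--(iv)} of Theorem~\ref{thmMain}.
\end{thmx}

We know of no earlier published counterexample to the conjecture. We have not tried to minimize the dimension. Our results say nothing about $C^\infty$ flows or volume-preserving flows, and we do not claim that the closure of $\cG$ has interior points.

The mechanism is as follows. Along typical orbits, half of the stable directions contract weakly and half contract very strongly, and the unstable rate lies in between. On a suitable horseshoe of almost full pressure, the weak coordinates of a point record its past. They contract so slowly that a $C^r$-small perturbation can read the last $T$ symbols and round the duration of this block of symbols to a multiple of an exponentially small number $\delta$. That is not enough, because the weak directions also transmit information from one block to the next. We therefore send the orbit, once per block, along a homoclinic orbit that exchanges the weak and strong directions. After a further small correction, the durations of different blocks are independent up to an error $\delta^2$. Many orbits then have lengths close to $\delta\Z$, which is incompatible with exponential estimates at a prescribed rate. To repeat the construction for smaller and smaller rates, we must keep the gap between the weak and strong exponents open. A random perturbation does this.

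Several ingredients have well-known precedents. Exchanging directions is the Ma\~n\'e--Bochi method for collapsing Lyapunov exponents \cite{Bo02}, used in H\"older classes in \cite{BV17}. The stabilizing effect of noise on exponents goes back to F.~Ledrappier and L.-S.~Young \cite{LY91}. Proposition~\ref{propSeparated} combines A.~Katok's horseshoes \cite{Ka80} with the transversality method \cite{PSi95}. Lemma~\ref{lmGraphs} is modeled on H.~Whitney's extension theorem \cite{Wh34} and on the center manifolds of C.~Bonatti and S.~Crovisier \cite{BC16}. We prove the versions that we need.

Section~\ref{sctNotation} fixes notation. Section~\ref{sctPrelim} describes the flows and a resonance condition that rules out \eqref{eqMixing} and \eqref{eqPOT}. Section~\ref{sctGap} shows that the gap persists and defines $\cG$. Section~\ref{sctDensity} proves that resonance is dense in $\cG$ (Theorem~\ref{thmDensity}). Section~\ref{sctGeneric} completes the proofs.

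\section{Notation}\label{sctNotation}

The letters $C$ and $c$ denote large and small positive constants that may change from line to line. We write $a\asymp b$ if $C^{-1}b\leq a\leq Cb$. \emph{Smooth} means $C^\infty$. Birkhoff sums are $S_n\tau\coloneqq\sum_{i=0}^{n-1}\tau\circ f^i$.

For a matrix $M$, we denote its $j$-th exterior power by $\wedge^jM$. A \emph{monomial matrix} is the product of a permutation matrix and an invertible diagonal matrix.

All words are admissible words of a subshift. The length of a word $w$ is $\abs{w}$, and $[w]$ is the corresponding cylinder. The measure of a set of words of equal length is the measure of the union of their cylinders.

Throughout, we fix an integer $r\geq2$ and put
\[
d\coloneqq4000r,\qquad K\coloneqq500r^2,\qquad \epsilon_0\coloneqq(10(d+K+3))^{-1}.
\]

\section{Preliminaries}\label{sctPrelim}

\subsection{A class of suspension flows}

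For a large integer $a$, the polynomial $X^{d+1}-aX^d+1$ has one root $\beta_0$ close to $a$ and $d$ simple roots of modulus $(1+o(1))a^{-1/d}$. Let $A_0$ be the automorphism of $\T^{d+1}$ defined by its companion matrix. We give the stable space a Euclidean norm for which $A_0$ is normal on it.

Fix a Markov partition for $A_0\times A_0$ and a periodic point outside the boundaries of its rectangles. Let $N_0$ be a large even multiple of the period, to be chosen in Proposition~\ref{propModel}. Put $A\coloneqq A_0^{N_0}\times A_0^{N_0}$, acting on $\T\coloneqq\T^{2d+2}$, and move the origin to the chosen point. Set
\[
\beta\coloneqq\beta_0^{N_0},\qquad\lambda\coloneqq\beta^{-1/(100r)}<1/4,\qquad
\Lambda\coloneqq\begin{pmatrix}\lambda I_d&0\\0&\lambda^{K+3}I_d\end{pmatrix}.
\]
We use linear coordinates $(s,u)\in E^s\oplus E^u=\R^{2d}\oplus\R^2$ and write $s=(x,y)$, where $x,y\in\R^d$ are the stable coordinates of the two factors. The map $A$ multiplies $u$ by $\beta$. We fix $a$ so large that, for every $N_0$, the singular values of $A|_{E^s}$ lie in $[\lambda^{1/40+\epsilon_0},\lambda^{1/40-\epsilon_0}]$.

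\begin{definition}[Systems]\label{defSystem}
A \emph{system} is a pair $(f,\tau)$ of $C^r$ maps $f\colon\T\to\T$ and $\tau\colon\T\to(3/4,5/4)$, where $f$ is the sum of $A$ and an $E^s$-valued function, and the derivative $D_sf\coloneqq Df|_{E^s}$ is everywhere invertible with $\norm{D_sf}<1/2$. The space of systems, with the $C^r$ topology, is $\cX^r$.
\end{definition}

Such an $f$ is an Anosov diffeomorphism with the same stable leaves as $A$. There is a homeomorphism $H_f$ with $H_f\circ f=A\circ H_f$ that moves each point a bounded distance along its stable leaf. The suspension of $f$ under $\tau$ is a transitive $C^r$ Anosov flow in dimension $2d+3=8000r+3$.

\subsection{Coding and loops}

Refining the chosen partition $N_0$ times gives a Markov partition for $A$, a mixing subshift of finite type $(\Sigma,\sigma)$, and a bounded-to-one coding $z_A\colon\Sigma\to\T$ \cite{Bo75}. We put $z_f\coloneqq H_f^{-1}\circ z_A$ and call $\omega$ an \emph{itinerary} of $z_f(\omega)$. Since stable leaves are contracted,
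\begin{equation}\label{eqCoding}
\dist(z_f(\omega),z_g(\omega))\leq2\norm{f-g}_{C^0},\qquad \dist(z_f(\omega),z_f(\omega'))\leq C2^{-m}
\end{equation}
whenever $\omega$ and $\omega'$ agree on $[-m,m]$. Here $C$ depends on a bound for $\norm{f}_{C^1}$.

The origin is interior to one rectangle, whose symbol we call $\sfp$. A \emph{loop} is a word $w$ that begins with $\sfp$ and can be followed by $\sfp$. Loops can be concatenated freely. A loop is \emph{trivial} if it is a power of $\sfp$.

Suppose for the rest of this subsection that $f(0)=0$. Orbits homoclinic to $0$ stay a definite distance from the boundaries of the rectangles. Hence a homoclinic point has a unique itinerary, and points within distance $e^{-k}$ of it share this itinerary on $[-ck,ck]$ for large $k$.

Write the rectangle $\sfp$ of $A$ as $\cR^s\times\cR^u$. For a loop $w$ of length $n$, the points whose $A$-itinerary begins with $w\sfp$ form a strip $\cR^s\times(u_w+\beta^{-n}\cR^u)$. There is a lattice vector $\nu_w$ such that $A^n-\nu_w$ maps this strip into $\cR^s\times\cR^u$. Lifting $f$ to $\R^{2d+2}$, we define $F_w=(F_w^x,F_w^y)$ and $\tau_w$ by
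\[
f^n(s,u_w+\beta^{-n}u)-\nu_w=(F_w(s,u),u),\qquad\tau_w(s,u)\coloneqq S_n\tau(s,u_w+\beta^{-n}u).
\]
Thus $s$ is the stable coordinate at the \emph{beginning} of the loop, and $u$ is the unstable coordinate at its \emph{end}. We use three standard consequences of contraction, valid for smooth systems with constants independent of $w$:
\begin{enumerate}
\item[(E1)] At time $i$, the orbit segments given by $(s,u)$ and $(s',u')$ are within distance $C(2^{-i}\abs{s-s'}+\beta^{i-n}\abs{u-u'})$.
\item[(E2)] The derivatives of $F_w$ and $\tau_w$ of each fixed positive order are bounded.
\item[(E3)] If $f$ is replaced by $g$, then $F_w$ changes by at most $C\norm{f-g}_{C^0}$, and $D_sF_w$ by at most $C\norm{f-g}_{C^1}$.
\end{enumerate}

A \emph{box} is a set $R=R^s\times U$ with $R^s=X\times Y$, where $X,Y\subseteq\R^d$ are closed balls of equal radius and $U\subseteq\R^2$ is a closed ball, all centered at $0$. It is \emph{adapted} if $H_f(2R)$ lies in the interior of the rectangle $\sfp$. Small boxes are adapted, and remain so for maps $C^0$-close to $f$.

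Given an adapted box, fix a smooth function $\chi$ supported in $2R$ and equal to $1$ near $R$, and set $\chi_w(s,u_w+\beta^{-n}u)\coloneqq\chi(s,u)$. Then $\norm{\chi_w}_{C^m}\leq C_m\beta^{mn}$. If $w$ begins with sufficiently many symbols $\sfp$, the Markov property gives:
\begin{equation}\label{eqCell}
\text{every itinerary of a point in the support of $\chi_w$ begins with $w\sfp$.}
\end{equation}

\subsection{Gibbs measures}

Let $\mu^0$ be the measure of maximal entropy of $\Sigma$. Let $\mu^1$ be the equilibrium state of $-h\,\tau\circ z_f$, where $h$ is the entropy of the flow. We identify both with their images under $z_f$. The unstable Jacobian of $f$ is cohomologous to the constant $\beta^2$, so $\mu^0$ is the SRB measure of $f$. Hence the normalized products $\fm^0,\fm^1$ of $\mu^0,\mu^1$ with Lebesgue measure are the SRB measure and the measure of maximal entropy of the flow \cite{BR75}.

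We recall the Gibbs property \cite{Bo75,PP90}. For a word $w$ of length $n$, a point $z\in z_f([w])$, and $\mu\in\{\mu^0,\mu^1\}$,
\begin{gather}
\mu^0[w]\asymp\beta^{-2n},\qquad\mu^1[w]\asymp e^{-hS_n\tau(z)},\label{eqGibbs}\\
\mu[ww']\asymp\mu[w]\,\mu[w'],\qquad e^{-Cn}\leq\mu[w]\leq Ce^{-cn}.\label{eqProduct}
\end{gather}
The constants are uniform over systems with bounded $C^1$ norms. On such a set of systems, $h$ is Lipschitz and $\mu^1$ is weakly continuous for the $C^0$ distance. In particular:
\begin{equation}\label{eqCompare}
\text{systems at $C^0$ distance $\leq1/n$ give comparable mass to words of length $\leq n$.}
\end{equation}

\subsection{The resonance condition}

\begin{definition}[Resonance]\label{defResonant}
Let $j\in\N$ and $\iota\in\{0,1\}$. A system is \emph{$(j,\iota)$-resonant} if there are an integer $T\geq j$, a set $\cW$ of loops of length $T$, and a $T$-Lipschitz function $\Theta\colon\T\to[-1/8,1/8]$ such that, with $\delta\coloneqq\beta^{-T/10}$:
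\begin{enumerate}
\item[(i)] $\mu^\iota(\cW)>e^{-T/j}$;
\item[(ii)] $\dist\bigl(S_T\tau(z)-\Theta(z)+\Theta(f^Tz),\,\delta\Z\bigr)<\delta^2$ for all $z\in z_f(\cW^{\Z})$.
\end{enumerate}
\end{definition}

This is an open condition in $\cX^r$, because $\cW^\Z$ is compact.

\begin{prop}\label{propResonance}
If a system is $(j,\iota)$-resonant for all $j$, then its flow is not exponentially mixing for $\fm^\iota$. If $\iota=1$, then \eqref{eqPOT} also fails for every $c>0$.
\end{prop}

\begin{proof}
Suppose that \eqref{eqMixing} holds. Fix $J\in\N$ with $2^J\geq\beta$. We fix a large integer $m$ below and then let $j\to\infty$. Put $\eta\coloneqq\delta^{3/2}$.

Consider the cylinders obtained by placing $m+2J$ loops from $\cW$ on the interval $[-JT,(m+J)T)$. By \eqref{eqCoding}, the function $S_{mT}\tau-\Theta+\Theta\circ f^{mT}$ varies by at most $CT2^{-JT}\leq\delta^2$ on each of them. By (ii), it therefore stays within $(m+1)\delta^2$ of one point $t\in\delta\Z\cap[mT/2,2mT]$. By (i) and \eqref{eqProduct}, these cylinders have total measure at least $(Ce^{T/j})^{-m-2J}$. So for large $j$, the cylinders belonging to some single value $t$ have measure at least $\delta^{5/4}$.

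Define a function on the suspension by
\[
\Phi(z,t')\coloneqq\max\bigl\{0,\,1-\abs{t'-\tfrac12-\Theta(z)}/\eta\bigr\},\qquad0\leq t'<\tau(z).
\]
Then $\int\Phi\,d\fm^\iota\leq C\eta$ and $\norm{\Phi}_{\Lip}\leq CT/\eta$. If $z$ lies in one of the selected cylinders and $\Phi(z,t')\geq1/2$, then $\Phi(\varphi_t(z,t'))\geq1/4$. Thus \eqref{eqMixing} gives
\[
c\,\eta\,\delta^{5/4}\leq\int\Phi\cdot(\Phi\circ\varphi_t)\,d\fm^\iota\leq C\eta^2+CT^2\eta^{-2}e^{-cmT/2}.
\]
For large $m$, the last term is $O(\eta^2)$. This is impossible as $j\to\infty$.

Now let $\iota=1$ and suppose that \eqref{eqPOT} holds. Each concatenation of $m$ loops from $\cW$ defines a periodic point at which $S_{mT}\tau$ is within $m\delta^2$ of $\delta\Z$. As above, and by \eqref{eqGibbs}, there is $t\in[mT/2,2mT]$ such that $\abs{S_{mT}\tau-t}<\eta$ for at least $c\delta^{5/4}e^{ht}$ of these points. Those of least period smaller than $mT$ lie on closed orbits of length at most $t/2+1$. Therefore
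\[
\frac{c\delta^{5/4}e^{ht}}{mT}-\pi(t/2+1)\leq\pi(t+\eta)-\pi(t-\eta)\leq C\eta e^{ht}+Ce^{(h-c)t}.
\]
For large $m$, this is again impossible as $j\to\infty$.
\end{proof}

\section{Persistence of a gap between Lyapunov exponents}\label{sctGap}

For a system and $\iota\in\{0,1\}$, put
\[
L_n^\iota\coloneqq\frac1n\int\log\norm{\wedge^dD_sf^n}\,d\mu^\iota,\qquad L^\iota\coloneqq\lim_{n\to\infty}L^\iota_n.
\]

\begin{definition}[Gap condition]
A system satisfies the \emph{gap condition} if, for $\iota=0$ and $\iota=1$,
\begin{gather}
\int\log\norm{D_sf}\,d\mu^\iota<\Bigl(1-\frac1d\Bigr)\log\lambda,\quad
\int\log\norm{\wedge^{d+1}D_sf}\,d\mu^\iota<(d+K+2)\log\lambda,\label{eqUpper}\\
L^\iota>(d+1)\log\lambda.\label{eqLower}
\end{gather}
\end{definition}

The inequalities \eqref{eqUpper} are open conditions. We cannot expect this of \eqref{eqLower}, since $L^\iota$ is in general only upper semicontinuous. Proposition~\ref{propPersist} is a substitute for openness. We start with a lemma.

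\begin{lemma}\label{lmTypical}
Fix a smooth system, $\iota\in\{0,1\}$, and $\epsilon>0$. For each large $n$, there is a set $\cT$ of words of length $n$ with $\mu^\iota(\cT)>1-\epsilon$ and with the following property. Suppose that $z$ has an itinerary beginning with a word in $\cT$, and that $\norm{M_i-D_sf(f^iz)}\leq e^{-\epsilon n}$ for $0\leq i<n$. Then $\Omega\coloneqq\wedge^dD_sf^n(z)$ satisfies
\[
\norm{\Omega}\geq e^{(L^\iota-\epsilon)n}\quad\text{and}\quad\norm{\wedge^d(M_{n-1}\cdots M_0)-\Omega}\leq e^{-\epsilon n/2}\norm{\Omega}.
\]
\end{lemma}

\begin{proof}
Write $L\coloneqq L^\iota$ and $\Omega_{i,j}(z)\coloneqq\wedge^dD_sf^{j-i}(f^iz)$, and let $\epsilon'$ be much smaller than $\epsilon$. Choose $l$ with $L^\iota_l<L+\epsilon'/2$. By submultiplicativity, $\log\norm{\Omega_{i,j}}$ is at most a constant plus the sum of the Lipschitz function $l^{-1}\log\norm{\Omega_{0,l}}$ along the orbit from time $i$ to time $j-1$. For $0\leq i\leq j\leq n$, such sums vary by a bounded amount on cylinders of length $n$.

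By the ergodic theorems of Birkhoff and Kingman, we can therefore choose $\cT$ so that each of its cylinders contains a point $z_0$ with $\norm{\Omega_{0,n}(z_0)}\geq e^{(L-\epsilon')n}$, and all its points $z$ satisfy
\begin{equation}\label{eqSub}
\norm{\Omega_{i,j}(z)}\leq e^{L(j-i)+\epsilon'n}\qquad(0\leq i\leq j\leq n).
\end{equation}
Suppose that each factor of $\Omega_{i,j}(z)$ is changed by at most $\zeta\leq e^{-2\epsilon'n}$. Expanding the product and using \eqref{eqSub}, we see that it changes by at most
\begin{equation}\label{eqPerturb}
e^{L(j-i)+\epsilon'n}\bigl((1+C\zeta e^{\epsilon'n})^n-1\bigr)\leq\zeta e^{L(j-i)+3\epsilon'n}.
\end{equation}

Take $i=n-j=\lceil10\epsilon'n\rceil$. By \eqref{eqSub} for the two ends, $\norm{\Omega_{i,j}(z_0)}\geq e^{L(j-i)-3\epsilon'n}$. The factors of $\Omega_{i,j}(z)$ and $\Omega_{i,j}(z_0)$ differ by at most $C2^{-10\epsilon'n}$, so \eqref{eqPerturb} gives $\norm{\Omega_{i,j}(z)}\geq\frac12\norm{\Omega_{i,j}(z_0)}$. Restoring the two ends gives $\norm{\Omega}\geq e^{Ln-C\epsilon'n}$, with $C$ independent of $\epsilon'$. Both assertions now follow, the second from \eqref{eqPerturb}.
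\end{proof}

\begin{prop}\label{propPersist}
Let $(f,\tau)$ be a smooth system with $f(0)=0$ that satisfies the gap condition. Let $\Gamma$ be the union of $\{0\}$ and finitely many orbits homoclinic to $0$. Then $\Gamma$ has a neighborhood $V$ with the following property.

Let $(f_k,\tau_k)$ be smooth systems with $f_k(0)=0$, indexed by a sequence of integers $k\to\infty$, such that:
\begin{enumerate}
\item[(a)] $\sup_k\norm{D_sf_k}<1/2$, and $\norm{f_k}_{C^1}$, $\norm{(D_sf_k)^{-1}}$, $e^{-k}\norm{f_k}_{C^2}$ are bounded;
\item[(b)] $\norm{f_k-f}_{C^0}+\norm{\tau_k-\tau}_{C^1}=O(e^{-k})$;
\item[(c)] $\norm{Df_k-Df}=O(e^{-k})$ outside the $e^{-k}$-neighborhood of a fixed finite set $Z\subseteq\Gamma$.
\end{enumerate}
Then for each $Q\geq1$ and all large $k$, there is a smooth system $(g_k,\tau_k)$ satisfying the gap condition, with $g_k=f_k$ on $V$ and $\norm{g_k-f_k}_{C^r}\leq e^{-Qk}$.
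\end{prop}

\begin{proof}
\emph{Step 1: the random perturbation.} Fix an adapted box $R$. Choose $m_0$ so that, for all maps $C^0$-close to $f$, a point whose itinerary reads $\sfp$ on $[-m_0,m_0]$ lies in $\frac14R$. Choose a loop $v_0$ that begins with many symbols $\sfp$ and does not occur in the itineraries of $\Gamma$. Call a loop \emph{marked} if it begins with $v_0\sfp^{m_0+1}$. The supports of the functions $\chi_v$, for $v$ marked, lie in the compact set $2R^s\times(u_{v_0}+2\beta^{-\abs{v_0}}U)$. This set misses $\Gamma$, and we let $V$ be its complement.

Let $m$ be a large integer, and let $n$ range over the numbers $2^imk$, $i\geq0$. Put $\ell_n\coloneqq\lfloor n^{1/4}\rfloor$ and $\alpha_n\coloneqq e^{-2Qk-\sqrt n}$. For each $n$ and each marked loop $v$ of length $\ell_n$, take a vector $t_{n,v}\in\R^{2d}$ and a $2d\times2d$ matrix $t'_{n,v}$, with all entries independent and uniform in $[-\alpha_n,\alpha_n]$. Define
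\[
g(z)\coloneqq f_k(z)+\sum_n\sum_v\chi_v(z)\,(t_{n,v}+t'_{n,v}s),\qquad z=(s,u).
\]
For fixed $n$ the supports are disjoint, so the $n$-th term has $C^j$ norm at most $C_j\alpha_n\beta^{j\ell_n}$. For large $k$, every realization of $(g,\tau_k)$ is therefore a smooth system with $\norm{g-f_k}_{C^r}\leq e^{-Qk}$. Below, constants are independent of $m$, $k$, $n$, and the realization, and $\mu_g$ denotes either measure of $(g,\tau_k)$.

\step{Step 2: the initial scale.} The orbit of $z_f(\omega)$ comes within $Ce^{-k}$ of $Z$ during the first $mk$ iterates only for a set of $\omega$ of $\mu_g$-measure at most $Cmke^{-ck}$. Outside this set, the derivatives $D_sg$ and $D_sf$ along the orbits with itinerary $\omega$ differ by $O(e^{-k})$ at these times. Together with the weak continuity of the measures, this gives \eqref{eqUpper} for $g$ when $k$ is large.

Apply Lemma~\ref{lmTypical} to $f$ with $n=mk$ and $\epsilon=1/(2m)$. By \eqref{eqCompare}, the exceptional words have $\mu_g$-measure at most $C/m$. Hence, for large $k$ and every realization,
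\begin{equation}\label{eqInitial}
L^\iota_{mk}(g,\tau_k)\geq L^\iota(f,\tau)-C/m.
\end{equation}

\step{Step 3: doubling the scale.} Put $a_{i,j}(\omega)\coloneqq\log\norm{\wedge^dD_sg^{j-i}(z_g(\sigma^i\omega))}$ and
\[
\Delta_n\coloneqq a_{-n,0}+a_{0,n}-a_{-n,n}\in[0,Cn].
\]
Then $L_n^\iota-L^\iota_{2n}=\frac1{2n}\int\Delta_n\,d\mu_g$.

\step{Claim.} The expectation of $\int\Delta_n\,d\mu_g$ is at most $C(Qk+\sqrt n)$.

\smallskip
Let $w$ be the part of $\omega$ in $[-C_1n,C_1n]$. Extend $w$ by fixed connecting words and by $\sfp^\infty$ on both sides to a sequence $\omega_w$. We have $\norm{g}_{C^2}\leq Ce^n$ and $a_{i,j}\geq-C(j-i)$. So \eqref{eqCoding} gives $\abs{\Delta_n(\omega)-\Delta_n(\omega_w)}\leq1$ if the constant $C_1$ is large. Let $g^\circ$ be $g$ with its $n$-th term removed. By \eqref{eqCompare},
\begin{equation}\label{eqWords}
\int\Delta_n\,d\mu_g\leq1+C\sum_w\mu_{g^\circ}[w]\,\Delta_n(\omega_w),
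\end{equation}
and the weights $\mu_{g^\circ}[w]$ are independent of the variables in the $n$-th term.

Call $w$ \emph{good} if no word of length $\lfloor\ell_n/3\rfloor$ occurs twice in it, and if a marked loop $v$ of length $\ell_n$, preceded by $\sfp^{m_0}$ and followed by $\sfp^{m_0+1}$, begins at some time $i\in[0,\sqrt n]$. By \eqref{eqProduct}, a repetition at two given positions has probability at most $Ce^{-c\ell_n}$. Also, each of about $n^{1/4}/2$ disjoint windows in $[0,\sqrt n]$ contains the required pattern with conditional probability at least $c$. So the words that are not good have measure at most $Cn^2e^{-cn^{1/4}}$, and their contribution to \eqref{eqWords} is bounded.

Fix a good word $w$, with $v$ and $i$ as above. Fix all the random variables except $(t,t')\coloneqq(t_{n,v},t'_{n,v})$. The loop $v$ occurs only once in $\omega_w$. By \eqref{eqCell}, the orbit with this itinerary meets the support of $\chi_v$ only at time $i$, at a point $(s_i,u_i)$ near which $\chi_v=1$. Consequently, the orbit up to time $i$ does not depend on $(t,t')$, and the later orbit depends only on $\bar t\coloneqq t+t's_i$. The derivative from time $-n$ to time $n$ has the form
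\[
M_+(\bar t)\,(M_0+t')\,M_-,
\]
where the middle factor is the derivative at time $i$, and $M_0,M_-$ are fixed. Moving the cut from time $0$ to time $i$ costs at most $C\sqrt n$, so
\[
\Delta_n(\omega_w)\leq C\sqrt n+\log\frac{\norm{\wedge^dM_+}\,\norm{\wedge^dM_-}}{\norm{\wedge^d(M_+(M_0+t')M_-)}}.
\]
The logarithm is nonnegative. The law of $(\bar t,t')$ is at most a constant times the uniform law on a product of two cubes. It therefore suffices to average over $t'$ with $\bar t$ fixed.

For a suitable orthogonal matrix $M_0+t'$, which aligns the top singular $d$-planes, the denominator equals the numerator. Hence some matrix coefficient $P(t')$ of $\wedge^d(M_+(M_0+t')M_-)$, taken between unit vectors, attains the value of the numerator at a point with $\norm{t'}\leq2$. This $P$ is a polynomial of degree at most $d$. The mean of $\log\abs{P}$ over the unit cube is bounded below on the unit sphere of the space of such polynomials. By rescaling, its mean over the cube of size $\alpha_n$ is at least $\log\sup_{\norm{t'}\leq2}\abs{P}-d\log(1/\alpha_n)-C$. This proves the claim.

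\smallskip
Summing over $n$, the expectation of $\sum_\iota\bigl(L^\iota_{mk}(g,\tau_k)-L^\iota(g,\tau_k)\bigr)$ is at most $C(Q/m+(mk)^{-1/2})$. Both terms of this sum are nonnegative. Choose a realization $g_k$ for which the sum is at most its expectation. If $m$ is large enough, \eqref{eqInitial} gives \eqref{eqLower} for $(g_k,\tau_k)$.
\end{proof}

\begin{prop}\label{propModel}
For a suitable $N_0$, there are a smooth system $(f_0,\tau_0)$ and a union $\Gamma$ of $\{0\}$ and finitely many homoclinic orbits such that:
\begin{enumerate}
\item[(i)] the gap condition holds;
\item[(ii)] the roof function takes different values at some two fixed points;
\item[(iii)] $\tau_0=1$ near $\Gamma$, and $f_0(s,u)=(\Lambda s,\beta u)$ near $0$;
\item[(iv)] for each permutation of the $2d$ stable coordinates, there is a nontrivial loop $\sfg$ such that $\sfp^\infty\sfg\sfp^\infty$ is the itinerary of a point of $\Gamma$, and $F_\sfg(s,u)=c_\sfg+B_\sfg s$ near $(0,0)$, where $B_\sfg$ is a monomial matrix inducing that permutation.
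\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a product map.} In each factor $\T^{d+1}$, choose finitely many disjoint products of a stable ball and an unstable interval, one of them centered at the origin. Choose slightly smaller concentric products, with total volume greater than $1-2\epsilon_0$. On each larger product take a cutoff $\gamma(s,u)\in[0,1]$ that is radial and non-increasing in $\abs{s}$, equals $1$ on the smaller product, and vanishes near the boundary. These choices do not depend on $N_0$.

Let $\lambda_1\coloneqq\lambda$, $\lambda_2\coloneqq\lambda^{K+3}$, and $\kappa_i\coloneqq\lambda_i\lambda^{-1/40}<1$. In the $i$-th factor, define a diffeomorphism $h_i$ by $s\mapsto(1-(1-\kappa_i)\gamma(s,u))s$ in the centered coordinates of each product, and by the identity elsewhere. The singular values of $D_sh_i$ lie in $[\kappa_i,C]$, with $C$ independent of $N_0$. Put $f\coloneqq A\circ(h_1\times h_2)$.

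For large $N_0$, we have $\norm{D_sf}<1/4$. In the $i$-th factor, the stable singular values of $f$ are at least $\lambda_i\lambda^{\epsilon_0}$ everywhere and at most $\lambda_i\lambda^{-\epsilon_0}$ on the smaller products. As $N_0\to\infty$, $\norm{f-A}_{C^0}\to0$, so $H_f$ tends to the identity. Since $H_f$ carries $\mu^0$ to Haar measure, both coordinates lie in the smaller products with $\mu^0$-probability at least $1-6\epsilon_0$ for large $N_0$. Fix such an $N_0$. By the choice of $\epsilon_0$, \eqref{eqUpper} holds for $\mu^0$. Also,
\begin{equation}\label{eqDet}
\int\log\abs{\det D_xf}\,d\mu^0>(d+1)\log\lambda,
\end{equation}
where $D_xf$ is the stable derivative of the first factor.

\step{Step 2: prescribing germs.} Given a point $q$ and a matrix $B$ with $\det B>0$ and $\norm{B}<1/4$, we can change $f$ in the ball of radius $\rho$ about $q$ so that its germ becomes $q+(s,u)\mapsto f(q)+(Bs,\beta u)$. Indeed, join $B_0\coloneqq B$ to $B_1\coloneqq D_sf(q)$ by a smooth path $B_t$ of invertible matrices of norm less than $1/4$. This is possible because $N_0$ is even. Write $f(q+z)=f(q)+(B_1s+E(z),\beta u)$, and replace $B_1s+E(z)$ by $B_ts+tE(z)$, where $t=\theta(\abs{z}/\rho)$. Here $\theta$ is a smooth function equal to $0$ near $0$ and to $1$ near $[1,\infty)$, with $\abs{\theta'(\xi)}\leq\epsilon/\xi$. The new stable derivative is $B_t+O(\epsilon+\rho)$. For fixed small $\epsilon$ and $\rho\to0$, the $C^1$ norm stays bounded and the $C^2$ norm is $O(1/\rho)$.

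Apply this at the origin in each factor separately, with $B=\lambda_iI_d$ and $\rho$ small. We get a product map, again denoted by $f$, that equals $(\Lambda s,\beta u)$ near $0$ and still satisfies \eqref{eqUpper} and \eqref{eqDet} for $\mu^0$. Choose one homoclinic orbit for each permutation, all distinct; this defines $\Gamma$. Let $\tau_0$ be $1$ plus a small bump near another fixed point. Then $\mu^1$ is close to $\mu^0$, so \eqref{eqUpper} and \eqref{eqDet} hold for $\mu^1$ too. Since $f$ is a product, \eqref{eqDet} implies \eqref{eqLower}.

Only finitely many points of $\Gamma$ lie outside the open set where $f$ is linear. At these points we prescribe the germs, with $\rho=e^{-k}$. We take $B=\Lambda$, except at one point of each homoclinic orbit, where we take the product of $\Lambda$ and the corresponding signed permutation matrix of determinant $1$. The resulting maps $f_k$ satisfy (iii), (iv), and the hypotheses of Proposition~\ref{propPersist}. Let $f_0\coloneqq g_k$ for a large $k$.
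\end{proof}

\begin{definition}\label{defG}
Let $\cG$ be the set of smooth systems that satisfy Properties~(i) and~(ii) of Proposition~\ref{propModel} and agree with $(f_0,\tau_0)$ on some neighborhood of $\Gamma$.
\end{definition}

Every system in $\cG$ also has Properties~(iii) and~(iv). Property~(iv) is preserved when symbols $\sfp$ are added at the ends of $\sfg$.

\section{A constructive proof of density}\label{sctDensity}

The aim of this section is the following theorem.

\begin{theorem}\label{thmDensity}
For each $j\in\N$ and $\iota\in\{0,1\}$, the $(j,\iota)$-resonant systems in $\cG$ are $C^r$-dense in $\cG$.
\end{theorem}

\subsection{Separated horseshoes}

A vector $v=(v_x,v_y)\in\R^{2d}$ is \emph{horizontal} if $\abs{v_y}<\abs{v_x}$. For a loop $w$ of length $n$, put $v\coloneqq s-s'$ and $v'\coloneqq F_w(s,u)-F_w(s',u)$, and consider the following conditions:
\begin{enumerate}
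\item[(H1)] If $\abs{v_y}\leq\abs{v_x}$, then $\abs{v'_y}\leq\frac12\abs{v'_x}$ and $\abs{v'_x}\geq\lambda^{4n}\abs{v_x}$.
\item[(H2)] If $v'$ is not horizontal, then $\abs{v_x}\leq\frac12\abs{v_y}$ and $\abs{v'_y}\leq\lambda^{Kn}\abs{v_y}$.
\end{enumerate}
Both conditions are preserved under concatenation of loops.

\begin{definition}[Separated families]
Let $R=R^s\times U$ be an adapted box on which $f(s,u)=(\Lambda s,\beta u)$ and $\tau=1$. A set $\cB$ of nontrivial loops of a common length $n$ is a \emph{separated family} on $R$ if, for all $b\in\cB$, $s,s'\in R^s$, and $u\in U$:
\begin{enumerate}
\item[(i)] $U_b\coloneqq u_b+\beta^{-n}U\subseteq\frac14U$ and $F_b(s,u)\in\frac14R^s$;
\item[(ii)] (H1) and (H2) hold for $b$;
\item[(iii)] $F_b(s,u)-F_{b'}(s',u)$ is horizontal for every $b'\in\cB\setminus\{b\}$.
\end{enumerate}
\end{definition}

\begin{prop}\label{propSeparated}
Let $(f,\tau)\in\cG$, $\iota\in\{0,1\}$, and $\varepsilon>0$. There is $(g,\tau)\in\cG$ with $\norm{g-f}_{C^r}<\varepsilon$ that has a separated family $\cB$, of some length $n'$, with $\mu^\iota(\cB^N)\geq e^{-\varepsilon n'N}$ for all $N\in\N$.
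\end{prop}

\begin{proof}
Choose an adapted box $R_0=R^s\times U_0$ such that $f$ is linear and $\tau=1$ on $2R_0$, and $2R_0$ lies in the neighborhood $V$ of Proposition~\ref{propPersist}. Call a loop $w$ \emph{padded} if $u_w+2\beta^{-\abs{w}}U_0\subseteq\frac18U_0$ and $F_w(2R_0)\subseteq\frac18R^s$. Adding a bounded number of symbols $\sfp$ at both ends makes any loop padded. We pad the loops $\sfg$. Below, $\epsilon>0$ is small and fixed, and $n_0\to\infty$.

\step{Step 1: the letters.} Consider the words of length $n_0$ from Lemma~\ref{lmTypical}. Keep those that do not contain $\sfp^{\lceil\epsilon n_0\rceil}$ and along which the Birkhoff averages of the two integrands in \eqref{eqUpper} exceed their integrals by at most $\epsilon$. These words have measure at least $1/2$. Complete each of them to a padded loop $w$ by adding a fixed number of symbols at each end, and let $M_w\coloneqq D_sF_w(0,0)$.

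Let $I,I'$ be the row and column sets of a $d\times d$ minor of $M_w$ of largest modulus. Choose $\sfg,\sfg'$ such that $B_\sfg$ maps the $x$-plane onto the coordinate plane $\R^{I'}$, and $B_{\sfg'}$ maps $\R^I$ onto the $x$-plane. Keeping a fixed proportion of the measure, we may assume that $\sfg,\sfg'$ do not depend on $w$. With $m_1\coloneqq\lceil\epsilon n_0\rceil$ and $m_2\coloneqq3dm_1$, define the \emph{letter}
\[
a\coloneqq\sfp^{m_2}\,\sfg\,\sfp^{m_1}\,w\,\sfp^{m_1}\,\sfg'\,\sfp^{m_2}.
\]
The letters form a set $\cA$ of loops of length $n=(1+O(\epsilon))n_0$, with $\mu^\iota(\cA)\geq e^{-C\epsilon n}$. We also use the trivial loop $o\coloneqq\sfp^n$.

At every point of $2R_0$, the derivative $M\coloneqq D_sF_a$ has the form
\[
M=\Lambda^{m_2}B_{\sfg'}\Lambda^{m_1}\,M'\,\Lambda^{m_1}B_\sfg\Lambda^{m_2},
\]
where $M'$ is the value of $D_sF_w$ at a point within $C\lambda^{m_1}$ of $(0,0)$. By (E1) and Lemma~\ref{lmTypical}, $\norm{\wedge^dM'-\wedge^dM_w}=o(\norm{\wedge^dM_w})$. So the $(I,I')$ minor of $M'$ is comparable to $\norm{\wedge^dM_w}$.

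All other factors are monomial matrices. Thus each $d\times d$ minor of $M$ is a minor of $M'$ times an explicit factor, and the upper left minor comes from the $(I,I')$ minor. The two matrices $\Lambda^{m_1}$ shrink this minor by a factor no smaller than $\lambda^{2d(K+3)m_1}$. The two matrices $\Lambda^{m_2}$ shrink each other minor by an additional factor of at most $\lambda^{(K+2)m_2}$. Let $P$ be the upper left $d\times d$ block of $M$. Since $(K+2)m_2-2d(K+3)m_1=dKm_1$, all other $d\times d$ minors are $o(\abs{\det P})$. If $\epsilon$ is small, the strict inequalities of the gap condition also give
\[
\abs{\det P}\geq\lambda^{(d+1)n},\qquad\norm{M}\leq\lambda^{(1-1/d)n},\qquad\norm{\wedge^{d+1}M}\leq\lambda^{(d+K+2)n}.
\]

\step{Step 2: the cone conditions.} The last inequalities give $\norm{P^{-1}}\leq\norm{P}^{d-1}/\abs{\det P}\leq\lambda^{-3n}$. By Cramer's rule,
\[
M=\begin{pmatrix}I_d&0\\ \alpha&I_d\end{pmatrix}\begin{pmatrix}P&0\\0&P'\end{pmatrix}\begin{pmatrix}I_d&\alpha'\\0&I_d\end{pmatrix}
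\]
with $\norm{\alpha},\norm{\alpha'}\leq1/10$ and $\norm{P'}\leq C\lambda^{(K+1)n}$, because the entries of $P'$ are $(d+1)\times(d+1)$ minors divided by $\det P$.

Let $\norm{g-f}_{C^1}\leq\lambda^{(K+1)n}$, and take two points of $2R_0$ with the same $u$ and with $\abs{v}\leq\lambda^{(K+1)n}$. Put $\xi\coloneqq v_x+\alpha'v_y$. By (E2) and (E3), the difference of their images under the map $F_a$ of $g$ is
\[
v'=(P\xi,\ \alpha P\xi)+O\bigl(\lambda^{(K+1)n}\abs{v}\bigr).
\]
If $\abs{v_y}\leq\abs{v_x}$, then $\abs{P\xi}\geq\frac9{10}\lambda^{3n}\abs{v_x}$, which gives (H1). If $v'$ is not horizontal, then $\abs{P\xi}\leq C\lambda^{(K+1)n}\abs{v}$ and $\abs{\xi}\leq C\lambda^{(K-2)n}\abs{v}$, which gives (H2). The same holds for $o$ with no restriction on $\abs{v}$, since $f$ is linear along $o$. For the letters and for $o$, we also have $\abs{v'}\leq\lambda^{n/2}\abs{v}$ for all $v$.

\step{Step 3: separation.} Put $N_1\coloneqq5K$ and $W\coloneqq16N_1$, and fix a large integer $J$. By \eqref{eqProduct}, each letter carries a negligible part of $\mu^\iota(\cA)$ if $\epsilon$ is small. So we can split $\cA$ into disjoint classes $\cA_1,\dots,\cA_J$, each of measure at least $\mu^\iota(\cA)/(2J)$. Let
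\[
\cB\coloneqq\bigl\{o^Wa_1\cdots a_Jo^W:a_i\in\cA_i\bigr\},\qquad n'\coloneqq(J+2W)n,\qquad R\coloneqq R^s\times\beta^{-n}U_0.
\]
If $\epsilon$ is small and $J$ is large, then $\mu^\iota(\cB)\geq e^{-\varepsilon n'/2}$.

Take vectors $t_a\in\R^d$, $a\in\cA$, independent and uniform in the ball of radius $\lambda^{2Kn}$. With the functions $\chi_a$ of the box $R_0$, define
\[
f_t(z)\coloneqq f\Bigl(z+\sum_{a\in\cA}\chi_a(z)\,(t_a,0,0)\Bigr).
\]
Then $\norm{f_t-f}_{C^r}\leq C\beta^{rn}\lambda^{2Kn}\leq\lambda^{(K+2)n}$. By \eqref{eqCell}, $f_t=f$ on $R$ and near $\Gamma$.

All letters have their first and last symbols other than $\sfp$ at the same positions, and have no run of $m_2$ symbols $\sfp$ between these positions. So in a word $bo$ with $b\in\cB$, a letter can occur only as one of the displayed $a_i$. By \eqref{eqCell}, the map $F_b$ of $f_t$ on $R$ is therefore the composition of the maps $s\mapsto F_a(s+(t_a,0),\cdot)$ of its successive letters, where $t_o\coloneqq0$.

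Regard $b\neq b'$ in $\cB$ as words in $\cA\cup\{o\}$, and let $i$ be the last place at which they differ. Follow them from arbitrary $s,s'\in R^s$, with a common final coordinate $u\in\beta^{-n}U_0$. Let $v_l$ be the difference of the stable coordinates after the $l$-th letter.

\step{Claim.} There is $t$ such that $\abs{v_{i+N_1}}\geq\frac32\lambda^{7nN_1}$ for all $b,b',s,s',u$.

\smallskip
Define $\bar v(t)$ in the same way as $v_{i+N_1}$, but start both orbits from $s=0$ after the letter $i-W$, and impose $u=0$ after the letter $i+2N_1$. By the contraction in Step~2 and by (E1), $\abs{\bar v-v_{i+N_1}}\leq C\lambda^{8nN_1}$. The function $\bar v$ is determined by $34N_1$ letters. So there are at most $C\beta^{68nN_1}=C\lambda^{-6800rnN_1}$ such functions.

Let $a$ be the $i$-th letter of $b$. Since the classes are disjoint, $a$ occurs once in $b$ and not at all in $b'$. If only $t_a$ is changed, to $\tilde t_a$, then (H1) shows that $\bar v$ changes by at least $\lambda^{4n(N_1+1)}\abs{t_a-\tilde t_a}$. The probability that $\abs{\bar v}\leq2\lambda^{7nN_1}$ is therefore at most
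\[
C\bigl(\lambda^{7nN_1-4n(N_1+1)-2Kn}\bigr)^d\leq C\lambda^{2dnN_1}=C\lambda^{8000rnN_1}.
\]
A union bound proves the claim.

\step{Step 4: conclusion.} Apply Proposition~\ref{propPersist} to the maps $f_t$, with $k=n$. We get $(g,\tau)\in\cG$ with $\norm{g-f_t}_{C^r}\leq\lambda^{8nN_1}$ and $g=f_t$ on $R_0$. By (E3), the differences for $g$ satisfy $\abs{v_{i+N_1}}\geq\lambda^{7nN_1}$.

For $l\geq2K+3$ we have $\abs{v_{i+l}}\leq\lambda^{(K+1)n}$, so Step~2 applies to these differences. If $v_{i+N_1}$ were not horizontal, repeated use of (H2) would give
\[
\abs{v_{i+N_1}}\leq C\lambda^{Kn(N_1-2K-3)}<\lambda^{7nN_1}.
\]
So it is horizontal, and by (H1) all later differences are too. This is Property~(iii) of a separated family. Property~(ii) follows from Step~2, because the prefix $o^W$ makes every difference smaller than $\lambda^{(K+1)n}$. Property~(i) follows from the prefix and the suffix. The bound on $\mu^\iota(\cB^N)$ for $g$ follows from \eqref{eqCompare} and \eqref{eqProduct} when $n$ is large.
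\end{proof}

\subsection{Smooth graphs through a separated horseshoe}

The next lemma has two parts. The first says that the relevant information about a long past is a uniformly smooth function of $(x,u)$. The second gives a uniformly smooth family of graphs along which a long future does not detect displacements.

\begin{lemma}\label{lmGraphs}
Let $\cB$ be a separated family of length $n$ on $R=X\times Y\times U$ for a smooth system. There is $C$ with the following property. For each $N\in\N$ and $s_*=(x_*,y_*)\in\frac14R^s$, there are smooth maps
\[
(\phi,\psi)\colon\R^d\times U\to\R^d\times\R,\qquad(\xi,\vartheta)\colon Y\times U\to\R^d\times\R
\]
of $C^{r+1}$ norm at most $C$, with $\psi(\cdot,0)=0$ and $(\xi,\vartheta)(y_*,\cdot)=0$. There are also smooth functions $\gamma_w$ on $\R^d\times U$, $w\in\cB^N$, with disjoint supports and $\norm{\gamma_w}_{C^r}\leq C\lambda^{-8rnN}$. For all $w\in\cB^N$ and $u\in\frac14U$, they satisfy:
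\begin{enumerate}
\item[(i)] If $s\in\frac14R^s$ and $(\bar x,\bar y)\coloneqq F_w(s,u)$, then $\gamma_w(\bar x,u)=1$ and
\[
\abs{\bar y-\phi(\bar x,u)}+\abs{\tau_w(s,u)-\tau_w(s,0)-\psi(\bar x,u)}\leq C\beta^{-nN/2}.
\]
\item[(ii)] If $y\in Y$, $u'\coloneqq u_w+\beta^{-nN}u$, and $s\coloneqq(x_*+\xi(y,u'),y)$, then
\[
F^x_w(s,u)=F^x_w(s_*,u)\quad\text{and}\quad\tau_w(s,u)=\tau_w(s_*,u)+\vartheta(y,u').
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Constants may depend on the system and on $\cB$, but not on $j$, $N$, or $s_*$. We use the interpolation inequality
\begin{equation}\label{eqInterp}
\norm{G}_{C^{r+1}}^2\leq C\norm{G}_{C^0}\norm{G}_{C^{2r+2}}
\end{equation}
on $\R^d\times U$ and on $Y\times U$.

Let $v\in\cB^j$. By (H1), $x\mapsto F_v^x((x,y),u)$ is injective on $X$, and the inverse of its derivative has norm at most $\lambda^{-4nj}$. Given $s=(x,y)\in\frac14R^s$, $y'\in Y$, and $u\in U$, there is a unique $x'=x_v(s,y',u)\in X$ with
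\[
F^x_v((x',y'),u)=F^x_v(s,u).
\]
Indeed, (H2) gives $\abs{x'-x}\leq\frac12\abs{y'-y}$ for any solution, so solutions stay in $\frac78X$. The set of $y'$ that admit a solution is thus open and closed in $Y$, and it contains $y$. For $y'=0$, the solution lies in $\frac12X$. By (H2), the orbits of $s$ and $(x',y')$ are within $C\lambda^{Kni}$ of each other after $i\leq j$ loops. By (E2) and the implicit function theorem, the $m$-th derivatives of $x_v$ are at most $C_m\lambda^{-8mnj}$.

\step{Step 1: the past.} Put
\[
E_v(s,u)\coloneqq\bigl(F_v^y(s,u),\ \tau_v(s,u)-\tau_v(s,0)\bigr),\qquad G_v(x,u)\coloneqq\bigl(F^x_v((x,0),u),\,u\bigr).
\]
Each $G_v$ embeds $X\times U$ in $\R^d\times U$. By separation and (H1), the images are disjoint for distinct $v\in\cB^j$. Fix a smooth $\gamma$ supported in the interior of $X$ and equal to $1$ on $\frac12X$. On the image of $G_v$, define
\[
\Pi_v(G_v(x,u))\coloneqq E_v((x,0),u),\qquad\gamma_v(G_v(x,u))\coloneqq\gamma(x),
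\]
and extend $\gamma_v$ by zero. Both functions have $C^m$ norm at most $C_m\lambda^{-8mnj}$.

\step{Claim.} If $s\in\frac14R^s$ and $\bar x\coloneqq F_v^x(s,u)$, then $\gamma_v(\bar x,u)=1$ and
\begin{equation}\label{eqPast}
\abs{E_v(s,u)-\Pi_v(\bar x,u)}\leq C\beta^{-nj/2}.
\end{equation}

Let $s'\coloneqq(x_v(s,0,u),0)$. Then $\gamma_v(\bar x,u)=1$ and $\Pi_v(\bar x,u)=E_v(s',u)$. The first components in \eqref{eqPast} differ by at most $C\lambda^{Knj}$. For the second, consider the four orbit segments given by $(s,u)$, $(s',u)$, $(s,0)$, $(s',0)$, and cut them after $\lfloor j/2\rfloor$ loops. Before the cut, pair the segments with the same initial stable coordinate. By (E1), their contribution is $O(\beta^{-nj/2})$. At the cut, all four stable coordinates are within $C\beta^{-nj/2}$ of each other, because $\lambda^K\leq\beta^{-1}$. After the cut, pair the segments with the same final unstable coordinate. By (E1), their contribution is again $O(\beta^{-nj/2})$. This proves the claim.

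\smallskip
Write $v=bv'$ with $b\in\cB$, and set $\Pi_\emptyset\coloneqq0$. The orbit that defines $\Pi_v$ enters $v'$ at a point of $\frac14R^s$. This point and the duration of $b$ change by $O(\beta^{-nj})$ when $u$ is replaced by $0$. For $j\geq2$, the claim for $v'$ therefore shows that on the image of $G_v$ we have $\gamma_{v'}=1$ and $\abs{\Pi_v-\Pi_{v'}}\leq C\beta^{-nj/2}$. Define
\[
(\phi,\psi)\coloneqq\sum_{j=1}^N\sum_{v\in\cB^j}\gamma_v\,(\Pi_v-\Pi_{v'}).
\]
For fixed $j$, the supports are disjoint. By \eqref{eqInterp}, the square of the $C^{r+1}$ norm of the $j$-th term is at most $C\lambda^{(50r-16(r+1))nj}$. So the sum is uniformly bounded in $C^{r+1}$. Where $\gamma_w=1$, the sum telescopes to $\Pi_w$, and \eqref{eqPast} gives (i). The second component of each $\Pi_v$ vanishes at $u=0$.

\step{Step 2: the future.} The sets $U_v=u_v+\beta^{-nj}U$, $v\in\cB^j$, are disjoint. For $y\in Y$ and $u'=u_v+\beta^{-nj}u\in U_v$, put $x\coloneqq x_v(s_*,y,u)$ and
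\[
\Xi_v(y,u')\coloneqq\bigl(x-x_*,\ \tau_v((x,y),u)-\tau_v(s_*,u)\bigr),\qquad\tilde\gamma_v(u')\coloneqq\tilde\gamma(u).
\]
Here $\tilde\gamma$ is smooth, supported in the interior of $U$, and equal to $1$ on $\frac14U$. These functions have $C^m$ norm at most $C_m(\beta\lambda^{-8})^{mnj}$, and $\Xi_v(y_*,\cdot)=0$.

Now write $v=v''b$ with $b\in\cB$, and set $\Xi_\emptyset\coloneqq0$. For $j\geq2$, we have $\tilde\gamma_{v''}=1$ on $U_v$. For $u'\in U_v$, compare the two points $(x,y)$ that define $\Xi_v(y,u')$ and $\Xi_{v''}(y,u')$. After $v''$, both orbits are within $C\lambda^{Knj}$ of the orbit of $s_*$. By (H1), the two values of $x$ differ by at most $C\lambda^{(K-4)nj}$. By (E2), it follows that $\abs{\Xi_v-\Xi_{v''}}\leq C\lambda^{(K-4)nj}$ on $Y\times U_v$. Define
\[
(\xi,\vartheta)\coloneqq\sum_{j=1}^N\sum_{v\in\cB^j}\tilde\gamma_v\,(\Xi_v-\Xi_{v''}).
\]
Since $K-4>(100r+8)(2r+2)$, the inequality \eqref{eqInterp} bounds this sum uniformly in $C^{r+1}$. Where $\tilde\gamma_w=1$, it telescopes to $\Xi_w$, which gives (ii).
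\end{proof}

\subsection{The resonant perturbation}

\begin{proof}[Proof of Theorem~\ref{thmDensity}]
By Proposition~\ref{propSeparated}, it suffices to approximate a system $(f,\tau)\in\cG$ that has a separated family $\cB$ of length $n$ on a box $R$, with $\mu^\iota(\cB^N)\geq e^{-nN/(2j)}$ for all $N$. We keep this system fixed and let an integer $l$ tend to infinity. Constants do not depend on $l$.

\step{Step 1: the blocks.} Choose a loop $\sfg$ whose permutation exchanges the $x$- and $y$-coordinates. Near $(0,0)$,
\[
F_\sfg((x,y),u)=c_\sfg+(B_1y,\,B_2x)
\]
with $B_1,B_2$ invertible. After adding symbols $\sfp$ at the ends of $\sfg$, we may assume that $c_\sfg\in\frac18R^s$ and $u_\sfg\in\frac18U$. Put $k\coloneqq100rl$, so that $\lambda^k=\beta^{-l}$. Put $N\coloneqq Jl$, where $J$ is a large constant, and define
\[
\sfm\coloneqq\sfp^k\,\sfg\,\sfp^l,\qquad\cW\coloneqq\{w\sfm:w\in\cB^N\},\qquad T\coloneqq nN+\abs{\sfm}.
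\]
If $J$ is large, then $T\leq2nN$ and, by \eqref{eqProduct},
\begin{equation}\label{eqWeight}
\mu^\iota(\cW)\geq e^{-2T/(3j)}.
\end{equation}
Let $\delta\coloneqq\beta^{-T/10}=\lambda^{10rT}$ and $\eta\coloneqq\beta^{-nN/2}$. Then $\eta=o(\delta^2)$.

Apply Lemma~\ref{lmGraphs} with $s_*\coloneqq\Lambda^lc_\sfg$. For each $w\in\cB^N$, choose $e_w\in[0,\delta)$ with
\begin{equation}\label{eqRound}
\tau_w(s_*,0)+\abs{\sfm}+e_w\in\delta\Z.
\end{equation}

\step{Step 2: the perturbation.} Consider an orbit that begins $\sfm$ with stable coordinate $(x,y)\in R^s$ and ends it with unstable coordinate $u\in U$. It begins $\sfg$ at the point
\[
(\tilde x,\tilde y,\tilde u)=\bigl(\lambda^kx,\ \lambda^{(K+3)k}y,\ u_\sfg+\beta^{-\abs{\sfg}-l}u\bigr).
\]
Its initial unstable coordinate is $\bar u\coloneqq\beta^{-k}\tilde u$, and its final $y$-coordinate is
\[
y^+\coloneqq y_*+\lambda^{(K+3)l+k}B_2x.
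\]
Define two functions of $(x,u)\in X\times U$ by
\begin{align*}
\zeta&\coloneqq-\lambda^{(K+3)k}\phi(x,\bar u)+\lambda^{-l}B_1^{-1}\xi(y^+,u),\\
\varrho&\coloneqq-\psi(x,\bar u)-\vartheta(y^+,u)+\sum_{w\in\cB^N}e_w\gamma_w(x,\bar u).
\end{align*}
Fix a smooth function $\chi^*$ supported in the interior of $R$, equal to $1$ on $\frac14R^s\times\bigcup_{b\in\cB}U_b$, and vanishing near $\{u=0\}$. This is possible because the loops of $\cB$ are nontrivial. Regard $x$ and $u$ as functions of $\tilde x$ and $\tilde u$, and let $\hat\chi\coloneqq\chi^*(x,\lambda^{-k}\tilde y,u)$. Near the point $q\coloneqq(0,0,u_\sfg)$ of $\Gamma$, set
\[
\hat f(\tilde x,\tilde y,\tilde u)\coloneqq f(\tilde x,\ \tilde y+\hat\chi\zeta,\ \tilde u),\qquad\hat\tau\coloneqq\tau+\hat\chi\varrho.
\]
Elsewhere, let $(\hat f,\hat\tau)\coloneqq(f,\tau)$. The perturbation is supported within $C\lambda^k$ of $q$ and vanishes near $q$. So it vanishes near $\Gamma$.

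We estimate its size. Recall that $\psi(\cdot,0)=0$ and $(\xi,\vartheta)(y_*,\cdot)=0$, and that these maps are bounded in $C^{r+1}$. In the variables $(x,u)$, it follows that
\[
\norm{\zeta}_{C^r}\leq C\lambda^{Kl},\qquad\norm{\varrho}_{C^r}\leq C\bigl(\beta^{-k}+\lambda^{Kl}+\delta\lambda^{-8rnN}\bigr).
\]
Multiplying by $\hat\chi$ and passing to the variables $(\tilde x,\tilde y,\tilde u)$ costs a factor $C\lambda^{-rk}=C\lambda^{-100r^2l}$. Hence, for large $l$,
\begin{equation}\label{eqSmall}
\norm{\hat f-f}_{C^r}+\norm{\hat\tau-\tau}_{C^r}\leq\lambda^l.
\end{equation}

\step{Step 3: the durations of the blocks.} Take the $\hat f$-orbit with itinerary $\cdots w_0\sfm\,w_1\sfm\cdots\in\cW^\Z$. Suppose that it meets the support of the perturbation at some time. By \eqref{eqCoding} and \eqref{eqSmall}, its itinerary then agrees with that of $q$ for $cl$ symbols on both sides. Runs of more than $2n$ symbols $\sfp$ occur only at the copies of $\sfm$. For large $l$, this can therefore happen only at the beginning of $\sfg$ in a copy of $\sfm$. In particular, the loops $w_i$ are governed by the unperturbed maps $F_{w_i}$ and $\tau_{w_i}$.

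Let $(s_i,u_i)=(x_i,y_i,u_i)$ be the point at the beginning of $w_i$, and $(\bar x_i,\bar y_i,\bar u_i)$ the point at its end. For large $l$, both stable coordinates lie in $\frac14R^s$. Also, $\bar u_i\in\frac14U$ and $u_i\in\bigcup_bU_b$. So $\hat\chi=1$ at each passage. By the definition of $\zeta$ and Lemma~\ref{lmGraphs}~(i),
\begin{align*}
x_{i+1}&=x_*+\lambda^lB_1\bigl(\lambda^{(K+3)k}\bar y_i+\zeta\bigr)\\
&=x_*+\xi(y_{i+1},u_{i+1})+\lambda^{l+(K+3)k}B_1\bigl(\bar y_i-\phi(\bar x_i,\bar u_i)\bigr)\\
&=x_*+\xi(y_{i+1},u_{i+1})+O(\eta).
\end{align*}
This holds for every $i$. Thus $s_i$ is within $O(\eta)$ of the point $s$ in Lemma~\ref{lmGraphs}~(ii), taken with $y=y_i$ and $u'=u_i$. Writing $w\coloneqq w_i$ and using (E2), we get
\[
\bar x_i=F^x_w(s_*,\bar u_i)+O(\eta),\qquad\tau_w(s_i,\bar u_i)=\tau_w(s_*,\bar u_i)+\vartheta(y_i,u_i)+O(\eta).
\]
Now apply Lemma~\ref{lmGraphs}~(i) with $s=s_*$. The duration of $w_i$ is
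\[
\tau_w(s_i,\bar u_i)=\tau_w(s_*,0)+\psi(\bar x_i,\bar u_i)+\vartheta(y_i,u_i)+O(\eta).
\]
Since $\gamma_w(\bar x_i,\bar u_i)=1$, the duration of the following copy of $\sfm$ is
\[
\abs{\sfm}-\psi(\bar x_i,\bar u_i)-\vartheta(y_{i+1},u_{i+1})+e_w.
\]
Adding these and using \eqref{eqRound}, we obtain
\begin{equation}\label{eqLattice}
\dist\bigl(S_T\hat\tau(s_i,u_i)-\vartheta(y_i,u_i)+\vartheta(y_{i+1},u_{i+1}),\ \delta\Z\bigr)\leq C\eta.
\end{equation}

Multiply $\vartheta$ by a fixed cutoff that is supported in $R$ and equals $1$ on $\frac14R$, and truncate the result at $\pm1/8$. This gives a function $\Theta$ on $\T$ with bounded Lipschitz constant. It agrees with $\vartheta$ at the points $(s_i,u_i)$ for large $l$, because $\vartheta(y_i,u_i)=O(\abs{y_i-y_*})$ tends to $0$.

\step{Step 4: restoring the gap.} By \eqref{eqSmall}, Proposition~\ref{propPersist} applies to the systems $(\hat f,\hat\tau)$, indexed by $l$. Since $T=O(l)$, it gives systems $(g,\hat\tau)\in\cG$ with $\norm{g-\hat f}_{C^r}\leq\delta^3$. By \eqref{eqCoding}, replacing $\hat f$ by $g$ changes the expression in \eqref{eqLattice} by $O(T\delta^3)$. So Property~(ii) of Definition~\ref{defResonant} holds for large $l$. Property~(i) follows from \eqref{eqWeight} and \eqref{eqCompare}. These systems converge to $(f,\tau)$ in $C^r$ as $l\to\infty$.
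\end{proof}

\section{Genericity}\label{sctGeneric}

\begin{proof}[Proof of Theorems~\ref{thmMain} and~\ref{thmGeneric}]
The set $\cG$ is nonempty by Proposition~\ref{propModel}. Its closure $\overline\cG$ in $\cX^r$ is a Baire space. By Theorem~\ref{thmDensity}, the $(j,\iota)$-resonant systems form an open dense subset of $\overline\cG$ for all $j$ and $\iota$. So do the systems whose roof function takes different values at two fixed points, since this condition is open and holds on $\cG$. The intersection of these countably many sets is residual, and in particular nonempty. Fix a system in it.

Proposition~\ref{propResonance} gives Properties~(ii), (iii), and~(iv).

Suppose that the strong foliations were jointly integrable. Then the continuous $1$-form that vanishes on both strong bundles and equals $1$ on the flow direction is closed \cite{Pl72}. It defines a real cohomology class whose value on each closed orbit is the length of that orbit. As $1$ is not an eigenvalue of $A$, the first cohomology of the suspension is spanned by the class that counts crossings of $\T$. The closed orbits through the fixed points of $f$ would therefore all have the same length, a contradiction.

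Finally, a transitive Anosov flow that is not topologically mixing is a suspension with constant roof, and so has jointly integrable strong foliations \cite{Pl72}. Hence our flow is topologically mixing. This proves Property~(i).
\end{proof}

\end{document}
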